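\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Nonlinear J-homomorphisms factor through K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The J-homomorphism maps a K-theory space to $QS^0$. Here we ask what happens when K-theory is traded for another spectrum $X$, and arbitrary maps of spaces are allowed. Our main theorem says that if $X$ is built from finitely many $MU$-modules, then every map $\Omega^\infty X\to QS^0$ factors through the K-theory localization of $X$, after completing at a prime and looping a bounded number of times. The sphere can be replaced by any finite spectrum, or by the suspension spectrum of the classifying space of a compact Lie group. For a single $MU$-module we determine exactly which stable stems can be reached: they make up the image of the complex J-homomorphism.
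\end{abstract}

\tableofcontents

\section*{Preface}
\subsection{Introduction}

\textit{Notation.} We fix a prime $p$, and write $L_1$ for localization at $p$-local K-theory. Maps of spaces are pointed, but they are not assumed to respect any addition. We abbreviate $\Omega^c\Omega^\infty X$ to $\Omega^{\infty+c}X$.\\

A unitary matrix gives a self-map of a sphere. The resulting map
$$J_{\mathbb C}\colon U\to QS^0$$
carries the homotopy groups of K-theory into the stable stems $\pi_*^S$, and at odd primes it accounts for their first chromatic layer. Clausen (\cite{clausen}) found $p$-adic relatives of this map, by quite different constructions, and showed that they produce the same classes in the stems of degree $4k-1$. He left open whether they produce anything else. He also raised the problem of reaching the higher chromatic layers, with the suggestion that the source might be a spectrum like $K(KU)$ and the target a delooping of $Pic(Sp)$ (\cite{clausen} Section 6.5).

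Any such construction would give, after looping, a map of spaces $\Omega^\infty X\to QS^0$. In this paper we study all such maps at once.

Say that a spectrum has \emph{$MU$-length at most $s$} if it is a retract of a spectrum built from $s$ modules over $MU$ by extensions. The spectra $MU$, $BP\langle n\rangle$, $E_n$, $ko_{(p)}$, $tmf_{(p)}$ and the $E(n)$-local sphere $L_nS$ all have finite $MU$-length (\ref{length}). Here is our main theorem.

\begin{theorem}\label{factor}
Let $X$ be a $p$-local spectrum of $MU$-length at most $s$. Let $F$ be the $p$-completion either of a finite spectrum or of $\Sigma^\infty_+BG$ for a compact Lie group $G$. Then for every map of spaces
$$g\colon \Omega^\infty X\to\Omega^\infty F,$$
the map $\Omega^{5s}g$ factors up to homotopy through $\Omega^{\infty+5s}X\to\Omega^{\infty+5s}L_1X$.
\end{theorem}

No finiteness, periodicity, or bound on the height is required of $X$, and the number of loops is independent of $p$, $F$ and $g$.

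Two classical splittings live at height one. The image-of-J space is a retract of $QS^0$, and by a theorem of Segal (\cite{segal}) the space $BU$ is a retract of $Q(\mathbb{CP}^\infty)$. Theorem \ref{factor} rules out analogs of both for $tmf$, for $E_n$ and for $L_nS$, when $n\geq 2$.

\begin{corollary}\label{nosplit}
In the situation of Theorem \ref{factor}:
\begin{enumerate}
\item In degrees $\geq 5s$, the map $g$ kills every element of $\pi_*X$ which dies in $\pi_*L_1X$;
\item The map $g$ is zero on $v_n$-periodic homotopy for all $n\geq 2$;
\item If $g$ has a retraction, then $K(n)_*X=0$ for all $n\geq 2$.
\end{enumerate}
\end{corollary}

When the target is the sphere and $s=1$, the method gives an exact answer, valid in every degree and at every prime. It also applies to sources which are not infinite loop spaces.

\begin{theorem}\label{imj}
Let $m\geq 1$, and let $Y$ be a pointed space. Suppose either that $Y=\Omega^\infty X$ for an $MU$-module $X$, or that
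$$\pi_{m+1}Y=\pi_{m+3}Y=\pi_{m+5}Y=\cdots=0.$$
Then every map $Y\to QS^0$ sends $\pi_mY$ into $J_{\mathbb C}(\pi_mU)$. The same holds with $QS^0$ replaced by $\Omega^\infty S_{\widehat p}$.
\end{theorem}

So a space whose homotopy is concentrated in even degrees reaches no positive stable stem. Among the spaces whose homotopy is concentrated in odd degrees, $U$ already reaches everything that can be reached. This characterizes the image of $J_{\mathbb C}$ with no reference to linear algebra. It also settles the case left open in Clausen's theorem on the image of J.

\begin{corollary}\label{wild}
For $p$ odd, the $p$-completion of Clausen's map $J_{\mathbb Q_p}\colon K(\mathbb Q_p)_{\geq 2}\to Pic(Sp)$ is zero on homotopy groups of odd degree.
\end{corollary}

Finally we give a variant of part 2 of Corollary \ref{nosplit} which asks for bounded height in place of finite $MU$-length.

\begin{theorem}\label{tel}
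Let $n\geq 2$, and let $X$ be a spectrum whose smash product with some finite spectrum of type $n+1$ is bounded above. Let $F$ be as in Theorem \ref{factor}. Then every map $\Omega^\infty X\to\Omega^\infty F$ is zero on $v_n$-periodic homotopy.
\end{theorem}

With $n=2$ and $p\geq 5$ this applies to $K(ku_{\widehat p})$ and $K(KU_{\widehat p})$ (\cite{ausoni}, \cite{bm}). Thus no map from these spectra to any delooping of $Pic(Sp)$ is nonzero on $v_2$-periodic homotopy.

Here is the idea behind all three theorems. For a finite abelian $p$-group $A$, the group $BA$ acts by translation on $Map(BA,Y)$, and every map of spaces respects this action. When $Y=\Omega^\infty S_{\widehat p}$, the Segal conjecture gives a translation-invariant way of extracting a constant from a function on $BA$. Such an extraction must kill derivatives. When $Y$ comes from an $MU$-module, we can instead calculate with functions on a formal group. And on a formal group of height at least two in characteristic $p$, the constant function $1$ is a derivative.

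\subsection{Outline of contents}

Section \ref{background} collects background, including the fact about formal groups just mentioned.

Section \ref{rigidsect} extracts what we need from the Segal conjecture.

Section \ref{factorsect} proves Theorem \ref{factor} and Corollary \ref{nosplit}. The proof compares two properties of a functor $D$, ``functions on $BA$ modulo derivatives''.

Section \ref{imjsect} proves Theorem \ref{imj} and Corollary \ref{wild}, by moving the question to $\mathbb{CP}^\infty$.

Section \ref{telsect} proves Theorem \ref{tel}, and Section \ref{remarks} records some things we have not settled.

\subsection{Earlier work}

Maps of \emph{spectra} from $MU$ to the sphere vanish, by a theorem of Ravenel (\cite{ravloc}). An unstable result of the same flavor is C.-N.\ Lee's theorem that $K(\mathbb Z/p,n)$ has no reduced stable cohomotopy for $n\geq 2$. Carmeli (\cite{carmeli}) computed the maps of spectra from $H\mathbb Z$ to $Pic(Sp)$. These last two results rest on the Segal conjecture, as ours do.

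In the positive direction, Westerland (\cite{west}) constructed a higher analog of the image of J in the Picard-graded homotopy of the $K(n)$-local sphere. Our theorems concern the unlocalized sphere, so there is no conflict.

Two ideas used below are borrowed. The action of $BA$ on geometric fixed points, combined with the Segal conjecture, is central to Yuan's work on the Frobenius (\cite{yuan}). And the realization of Bott periodicity by unstable maps into $\Sigma\mathbb{CP}^\infty$ is due to Toda (\cite{toda}).

\section{Background and notation}\label{background}

\subsection{Translation}\label{trans}

For a spectrum $X$ and an unpointed space $K$, let $X^K$ be the spectrum of maps from $\Sigma^\infty_+K$ to $X$. Thus $\Omega^\infty X^K=Map(K,\Omega^\infty X)$. We call $X\to X^K$ the inclusion of the constants.

If $A$ is a compact abelian Lie group, then $BA$ is a topological abelian group. It acts on $X^{BA}$ by translation, fixing the constants. Identify $\Sigma^\infty BA$ with the fiber of $\Sigma^\infty_+BA\to S$. Then for any pointed map $M\to BA$ the action restricts to a map
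$$a_M\colon M\wedge X^{BA}\to X^{BA},$$
which we call the \emph{reduced action}.

We will need to know that the inclusion $\Sigma^\infty M\to\Sigma^\infty_+M$ exists after a single suspension. Indeed, $\Sigma(M_+)$ is the unreduced suspension of $M$ with its two poles identified, and the quotient map gives
$$\sigma\colon \Sigma M\to\Sigma(M_+).$$
This is a homotopy section of the collapse $\Sigma(M_+)\to\Sigma M$. Its composite with the projection $\Sigma(M_+)\to S^1$ factors through an interval, so is null.

\subsection{The circle}\label{circle}

Let $T$ be the circle group, and let $R$ be the ring spectrum $\Sigma^\infty_+BT$. The inclusion $S^2\subset BT$ gives a reduced class $\beta\in\pi_2R$. We have
$$\pi_0R=\mathbb Z,\qquad \pi_1R=\mathbb Z/2\cdot\eta,\qquad \pi_2R=\mathbb Z\cdot\beta\oplus\mathbb Z/2\cdot\eta^2,\qquad \eta\beta=0.$$
Using $\sigma$ a total of $t$ times and then multiplying in $BT$, we get a map of \emph{spaces}
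$$\zeta_t\colon S^{2t+1}\to\Sigma\big((S^2)^{t}_+\big)\to\Sigma(BT_+)$$
which stabilizes to $\beta^t$.

Translation makes $X^{BT}$ an $R$-module, and we write $\partial$ for the action of $\beta$. An element $\phi\in\pi_eX^{BT}$ is a map $\Sigma^eR\to X$, so it can be evaluated on $b\in\pi_*R$ to give $\langle\phi,b\rangle\in\pi_*X$. We have $\langle a\phi,b\rangle=\langle\phi,ab\rangle$. In particular
$$\langle\phi,\beta^t\rangle=(\partial^t\phi)(0),$$
where $(0)$ denotes restriction to the base point.

To compare with finite groups, let $M_k=S^1\cup_{p^k}e^2$. The pinch map $M_k\to S^2\subset BT$ represents a cohomology class killed by $p^k$, so it lifts to $B\mathbb Z/p^k$. We fix such a lift. Then restriction from $X^{BT}$ to $X^{B\mathbb Z/p^k}$ intertwines the composite
$$M_k\wedge X^{BT}\overset{pinch}{\longrightarrow}\Sigma^2X^{BT}\overset{\partial}{\longrightarrow}X^{BT}$$
with the reduced action $a_{M_k}$.

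\subsection{The invariant derivation}\label{derivation}

We have $\pi_*MU^{BT}=MU_*[[x]]$, with $x$ in degree $-2$. Here $\partial\phi$ is the coefficient of $x'$ in $\phi(x+_{MU}x')$. Thus $\partial$ is the invariant derivation of the universal formal group law, normalized by $(\partial x)(0)=1$.

Modulo $p$ the operator $\partial^p$ is again an invariant derivation, so
$$\partial^p\equiv v\,\partial \pmod p$$
for some $v\in MU_{2p-2}$. This $v$ is the Hasse invariant, which agrees with $v_1$ modulo $p$, up to a unit. Set $I=(p,v)\subset MU_*$.

\begin{lemma}\label{one}
There is an $f\in\pi_{-2}MU^{BT}$ such that $\epsilon:=1-\partial f$ lies in $I\cdot MU_*[[x]]$.
\end{lemma}
\begin{proof}
Work modulo $I$, so that $\partial^p=0$. The series $u=\partial^{p-1}(x^{p-1})$ has constant term $(p-1)!$, hence is a unit, and $\partial u=0$. So $f=u^{-1}\partial^{p-2}(x^{p-1})$ satisfies $\partial f=1$. Any homogeneous lift of $f$ will do.
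\end{proof}

\subsection{K-theory localization}\label{loc}

There is a sequence $V_1\to V_2\to\cdots$ of finite $p$-local spectra of type $\geq 2$, mapping to $S_{(p)}$, such that
$$L_1X\simeq\operatorname{colim}_\alpha\ cofib(V_\alpha\wedge X\to X)$$
for all $p$-local $X$. This is the height one telescope theorem of Mahowald and Miller; see \cite{bous} Section 4.

If $V$ has type $\geq 2$, then $v_1^{-1}MU\wedge V=0$ (\cite{ravloc} Section 2). So $p$ and $v$ are nilpotent in the ring $MU_*(V\wedge V^\vee)$ of $MU$-linear endomorphisms of $V\wedge MU$, where $V^\vee$ is the dual of $V$. Hence there is an $r$ such that, for every $MU$-module $N$, every element of $I^r$ acts on $V\wedge N$ by a null map.

\subsection{Spectra of finite $MU$-length}\label{length}

The spectra of finite $MU$-length form the thick subcategory generated by the $MU$-modules. Every complex oriented ring spectrum $E$ has length one, being a retract of $MU\wedge E$. Every $E(n)$-local spectrum has finite length, by the Hopkins--Ravenel theorem (\cite{orange} Chapter 8). The spectra $ko_{(p)}$ and $tmf_{(p)}$ become complex oriented ring spectra after smashing with a suitable finite spectrum of type $0$ (see \cite{mathew}), so they have finite length by the thick subcategory theorem (\cite{hs}).

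\section{Rigidity}\label{rigidsect}

In this section we isolate the property of the target which drives the proofs.

\begin{definition}
A $p$-complete spectrum $F$ is \emph{rigid} if its homotopy groups are finitely generated $\mathbb Z_p$-modules and, for every finite abelian $p$-group $A$, the inclusion of the constants $F\to F^{BA}$ has a $BA$-equivariant retraction $\rho_A$.
\end{definition}

Any shift of a rigid spectrum is rigid.

\begin{proposition}\label{rigid}
The $p$-completion of a finite spectrum is rigid. So is the $p$-completion of $\Sigma^\infty_+BG$, for $G$ a compact Lie group.
\end{proposition}
\begin{proof}
Let $F^{\tau A}$ be the $p$-completed geometric fixed points of the Borel $A$-spectrum $F$ with trivial action. It is the completed cofiber of
$$\operatorname{colim}_{q}\ \lim_{BA}q_!q^*F\longrightarrow\lim_{BA}F=F^{BA},$$
where $q$ runs over the category of connected covering spaces of $BA$ of degree $>1$. This description involves only the unpointed space $BA$. So translation acts on the whole sequence
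$$F\to F^{BA}\to F^{\tau A},$$
and it acts trivially on the first term.

Suppose $F$ is the completion of a finite spectrum. The Segal conjecture (\cite{carlsson}) says that a finite genuine $A$-spectrum agrees $p$-adically with its Borel completion. On geometric fixed points this says that $F\to F^{\tau A}$ is an equivalence. Its inverse is automatically equivariant, and this gives $\rho_A$.

Now suppose $F$ is the completion of $\Sigma^\infty_+BG$. There are maps
$$\coprod_{\lambda}BZ(\lambda)\to Map(BA,BG),\qquad \Sigma^\infty_+Map(BA,BG)\to F^{BA}\to F^{\tau A},$$
where $\lambda$ runs over the conjugacy classes of homomorphisms $A\to G$ and $Z(\lambda)$ is the centralizer. The first map is a mod $p$ homology equivalence (\cite{dz}). The composite from $\Sigma^\infty_+\coprod BZ(\lambda)$ to $F^{\tau A}$ is a $p$-adic equivalence, by the Segal conjecture for equivariant classifying spaces (\cite{msz}). So $F^{\tau A}$ is equivariantly the completion of $\Sigma^\infty_+Map(BA,BG)$, and $F$ is the summand belonging to the component of the constant maps. As $BA$ is connected, projection to this summand is equivariant.
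\end{proof}

Let $F$ be rigid, $X$ any spectrum, and $g\colon\Omega^\infty X\to\Omega^\infty F$ any map. Define $g_A$ to be the composite
$$\Omega^\infty X^{BA}\overset{Map(BA,g)}{\longrightarrow}\Omega^\infty F^{BA}\overset{\rho_A}{\longrightarrow}\Omega^\infty F.$$
Then $g_A$ restricts to $g$ on the constants. It is also a map of pointed $BA$-spaces, for the trivial action on the target. The next lemma is the precise sense in which $g_A$ kills derivatives.

\begin{lemma}\label{kill}
Let $M\to BA$ be a pointed map, let $L$ be a suspension, and let $z\colon\Sigma^\infty L\to X^{BA}$. Then the map $M\wedge L\to\Omega^\infty X^{BA}$ adjoint to $a_M\circ(M\wedge z)$ becomes null after composing with $g_A$.
\end{lemma}
\begin{proof}
Since $L$ is a suspension, $\sigma$ (\ref{trans}) lets us write this map as
$$M\wedge L\overset{\sigma}{\longrightarrow}M_+\wedge L\overset{z}{\longrightarrow}BA_+\wedge\Omega^\infty X^{BA}\overset{act}{\longrightarrow}\Omega^\infty X^{BA}.$$
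By invariance of $g_A$, its composite with the last two maps factors through the projection $M_+\wedge L\to L$. That projection kills $\sigma$.
\end{proof}

\section{Proof of the factorization theorem}\label{factorsect}

Fix $r\geq 1$ for the moment. Set $A=(\mathbb Z/p^r)^r\subset T^r$ and $M=M_r$. The $r$ coordinates give $r$ maps $M\to BA$ (\ref{circle}), with reduced actions $a_1,\ldots,a_r$. For a spectrum $X$ put
$$DX=cofib\Big(\bigvee_{i=1}^rM\wedge X^{BA}\overset{(a_i)}{\longrightarrow}X^{BA}\Big).$$
This $D$ is an exact functor, and the constants give a natural transformation $\iota\colon X\to DX$. We will show that every map to a rigid target extends along $\iota$ after looping, whereas $\iota$ is null on $MU$-modules killed by $I^r$.

\begin{proposition}\label{extend}
Let $F$ be rigid, $X$ any spectrum, and $g\colon\Omega^\infty X\to\Omega^\infty F$ a map. Then $\Omega^5g$ factors up to homotopy through $\Omega^{\infty+5}\iota$.
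\end{proposition}
\begin{proof}
Write $a\colon W\to X^{BA}$ for the map whose cofiber is $DX$. We claim that for every pointed space $K$ and every $w\colon\Sigma^\infty\Sigma^4K\to W$, the adjoint of $a\circ w$ is killed by $g_A$.

Composition with $g_A$ is additive on maps out of a suspension, so we may assume that $w$ lands in a single summand $M\wedge X^{BA}$, say the $i^{th}$. The Moore spectrum is self-dual, via a stable map $\delta\colon S^3\to M\wedge M$. Hence
$$w=(M\wedge z)\circ(\delta\wedge\Sigma K)$$
for some $z\colon\Sigma^\infty L\to X^{BA}$, where $L=M\wedge\Sigma K$. The space $M\wedge M\wedge S^1$ is $2$-connected, so by Freudenthal's theorem $\Sigma\delta$ comes from a map of spaces $S^4\to M\wedge M\wedge S^1$. Thus the adjoint of $a\circ w$ is a composite of maps of spaces
$$\Sigma^4K\to M\wedge L\to\Omega^\infty X^{BA},$$
in which the second map is adjoint to $a_i\circ(M\wedge z)$. Lemma \ref{kill} now gives the claim.

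Taking $K=\Omega^{\infty+4}W$, we see that the composite
$$\Omega^{\infty+4}W\longrightarrow\Omega^{\infty+4}X^{BA}\overset{\Omega^4g_A}{\longrightarrow}\Omega^{\infty+4}F$$
is null. The fiber of the first map is $\Omega^{\infty+5}DX$. So a nullhomotopy yields a map $\Omega^{\infty+5}DX\to\Omega^{\infty+5}F$ whose restriction to $\Omega^{\infty+5}X^{BA}$ is $\Omega^5g_A$. Its further restriction to the constants is $\Omega^5g$.
\end{proof}

\begin{proposition}\label{null}
Let $N$ be an $MU$-module on which every element of $I^r$ acts by a null map. Then $\iota\colon N\to DN$ is null.
\end{proposition}
\begin{proof}
A series $\phi\in MU_*[[x_1,\ldots,x_r]]=\pi_*MU^{BT^r}$ of degree $d$ gives, by multiplication and then restriction, a map
$$[\phi]\colon\Sigma^dN\to N^{BT^r}\to N^{BA}.$$
We must show that $[1]$ dies in $DN$. Let $\partial_i$ be the invariant derivation in the variable $x_i$. With $f$ and $\epsilon$ as in Lemma \ref{one}, put $\phi_i=f(x_i)\prod_{j<i}\epsilon(x_j)$. A telescoping sum gives
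$$1=\prod_{i=1}^r\epsilon(x_i)+\sum_{i=1}^r\partial_i\phi_i.$$
The product has the form $\sum_jp^jv^{r-j}\psi_j$ for some series $\psi_j$, so it contributes zero. As for the other terms, by \ref{circle} the composite
$$M\wedge\Sigma^{-2}N\overset{pinch}{\longrightarrow}N\overset{[\partial_i\phi_i]}{\longrightarrow}N^{BA}$$
is $a_i\circ(M\wedge[\phi_i])$, which dies in $DN$. But $p^r$ is null on $N$, so this pinch map has a section. Hence $[\partial_i\phi_i]$ dies in $DN$ as well.
\end{proof}

Let $\iota^s\colon X\to D^sX$ be the $s$-fold iterate of $\iota$. By naturality we have
$$\iota^s_X=\iota_{D^{s-1}X}\circ\iota^{s-1}_X=D(\iota^{s-1}_X)\circ\iota_X.$$

\begin{lemma}\label{iterate}
Let $X$ have $MU$-length at most $s$, and let $V$ be finite of type $\geq 2$. If $r$ is large enough, then $\iota^s$ is null on $V\wedge X$.
\end{lemma}
\begin{proof}
Choose $r$ as in \ref{loc}. By Proposition \ref{null}, $\iota$ is null on $V\wedge N$ for every $MU$-module $N$. The claim passes to retracts, so it is enough to treat extensions.

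Let $Z'\to Z\to Z''$ be a cofiber sequence, with $\iota$ null on $Z''$ and $\iota^{s-1}$ null on $Z'$. Then $\iota_Z$ lifts to $DZ'$. So $\iota_Z^s=D(\iota_Z^{s-1})\circ\iota_Z$ factors through $D(\iota_{Z'}^{s-1})$, which is null. We conclude by induction on $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
We will use only that $F$ is rigid (Proposition \ref{rigid}). Let $X_\alpha$ be the cofiber of $V_\alpha\wedge X\to X$, as in \ref{loc}.

Fix $\alpha$, and choose $r$ by applying Lemma \ref{iterate} to $V_\alpha$. Then $\iota^s\colon X\to D^sX$ is null on $V_\alpha\wedge X$, so it factors through $X_\alpha$. On the other hand, $D$ commutes with shifts and shifts of $F$ are rigid. So $s$ applications of Proposition \ref{extend} show that $\Omega^{5s}g$ factors through $\Omega^{\infty+5s}\iota^s$. Therefore the set
$$\mathcal E_\alpha\subseteq[\Omega^{\infty+5s}X_\alpha,\Omega^{\infty+5s}F]$$
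of classes extending $\Omega^{5s}g$ is nonempty.

The homotopy groups of $F$ are finitely generated over $\mathbb Z_p$. So the $F$-cohomology of any CW-complex is the limit of that of its finite subcomplexes, and is a profinite group in a natural way. The $\mathcal E_\alpha$ thus form a tower of nonempty compact Hausdorff spaces, and this tower has nonempty limit. By the Milnor sequence, a point of the limit comes from a map defined on
$$\operatorname{colim}_\alpha\Omega^{\infty+5s}X_\alpha\simeq\Omega^{\infty+5s}L_1X.$$
This map is the required extension.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nosplit}]
Part 1 is immediate. Part 2 holds because $L_1X$ has no homotopy with coefficients in a finite spectrum of type $\geq 2$. If $g$ has a retraction, then part 2 says that $X$ has no $v_n$-periodic homotopy for $n\geq 2$. That is, $X$ is acyclic for the telescope $T(n)$, and hence for $K(n)$.
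\end{proof}

\section{The image of J}\label{imjsect}

Now we prove Theorem \ref{imj}. Since only one homotopy class is at stake, we can modify the class itself and avoid looping. We will keep modifying it until it factors through a suspension of $BT$, whose stable cohomotopy is known.

\subsection{Moving a class to $BT$}

\begin{proposition}\label{move}
Let $X$ be an $MU$-module, $F$ a rigid spectrum, and $g\colon\Omega^\infty X\to\Omega^\infty F$ a map. Let $t\geq 1$, and suppose $\pi_{2t+2}F$ is finite. Then for each $y\in\pi_{2t+2}X$ there is an $h\in\pi_2F^{BT}$ with
$$g_*y=\langle h,\beta^t\rangle.$$
\end{proposition}
\begin{proof}
Choose $k\geq 1$ such that $p^k$ kills $\pi_{2t+2}F$. Set $A=\mathbb Z/p^k$, and let $g'\colon\Omega^\infty X^{BT}\to\Omega^\infty F$ be restriction to $BA$ followed by $g_A$.

Let $z\in\pi_{2t}X^{BT}$. By \ref{circle} and Lemma \ref{kill}, the class $g'_*(\partial z)$ becomes null on composing with the pinch map $M_k\wedge S^{2t}\to S^{2t+2}$. So it is divisible by $p^k$, and hence zero. Taking $z=fy$, with $f$ as in Lemma \ref{one}, we get
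$$g_*y=g'_*(y)=g'_*(y-\partial(fy))=g'_*(\epsilon y).$$
Now $X^{BT}$ is again an $MU$-module, and if $y\in I^j\pi_*X$ then $\epsilon y\in I^{j+1}\pi_*X^{BT}$. Replacing $(X,g,y)$ by $(X^{BT},g',\epsilon y)$ repeatedly, we may therefore assume that $y\in I^j\pi_*X$ with $j$ as large as we like.

Put $c=(\partial^{1+t(p-1)}x)(0)\in MU_*$. From $\partial^p\equiv v\partial$ we get $c\equiv v^t$ modulo $p$. So the ideal $(p^k,c)$ contains a power of $I$, and we may assume that $y=cw+p^ky'$. Then $g_*y=g_*(cw)$. The element
$$\phi=(\partial^{1+t(p-2)}x)\cdot w\in\pi_2X^{BT}$$
has $\langle\phi,\beta^t\rangle=cw$. By \ref{circle}, this means that $cw$ is a composite of maps of spaces
$$S^{2t+2}\overset{\Sigma\zeta_t}{\longrightarrow}\Sigma^2(BT_+)\overset{\phi}{\longrightarrow}\Omega^\infty X.$$
So we can take $h$ to be the adjoint of $g\circ\phi$.
\end{proof}

\subsection{The stable cohomotopy of $BT$}

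Consider the norm map $\Sigma R=\Sigma S_{hT}\to S^{hT}=S^{BT}$. It is natural in the space $BT$, hence equivariant for translation. Its source is a free $R$-module on one class of degree $1$. Let $\tau\in\pi_1S^{BT}$ be the image of that class.

\begin{proposition}\label{cp}
Let $e\geq 0$ and $h\in\pi_e(S_{\widehat p})^{BT}$. There are $b_0,b_1,\ldots\in\pi_{e-1}R_{\widehat p}$ such that, for all $t\geq 1$,
$$\langle h,\beta^t\rangle=\sum_{i\geq 0}p^{it}\langle\tau,b_i\beta^t\rangle.$$
\end{proposition}
\begin{proof}
We recall the standard consequence of the Segal conjecture for cyclic groups (c.f.\ \cite{ravseg}, \cite{bhm}). All spectra in this proof are $p$-completed. Let $C_k\subset T$ be the subgroup of order $p^k$. The Segal conjecture and the tom Dieck splitting give
$$S^{BC_k}/S\simeq\prod_{0\leq i<k}\Sigma^\infty_+B(C_k/C_i),$$
where the $i^{th}$ factor maps in by the norm for $C_k/C_i$ followed by inflation. Restriction to $C_{k-1}$ is the transfer on the factors with $i<k-1$, and is zero on the last factor. The limit of $\Sigma^\infty_+B(C_k/C_i)$ along the transfers is $\Sigma\Sigma^\infty_+B(T/C_i)$. So in the limit over $k$ we find
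$$\pi_e(S^{BT}/S)\simeq\prod_{i\geq 0}\pi_{e-1}R.$$
Here an element $b$ of the $i^{th}$ factor corresponds to the pullback of $b\tau$ along the $p^i$-th power map of $BT$. That map induces a ring endomorphism of $R$ sending $\beta$ to $p^i\beta$. So this pullback takes the value $p^{it}\langle\tau,b\beta^t\rangle$ on $\beta^t$.

Let $(b_i)$ correspond to $h$. The constants vanish on $\beta^t$, so it remains only to justify evaluating term by term. Choose $N$ such that $p^N$ kills $\pi_{e+2t}S$. Then $\langle h,\beta^t\rangle$ is determined by its image in $\pi_{e+2t}(S/p^N)$. The map $\operatorname{colim}_kBC_k\to BT$ is a mod $p$ homology equivalence, so the reduction of $\beta^t$ modulo $p^N$ comes from $\Sigma^\infty BC_k/p^N$ for all large $k$. For such $k$, the value $\langle h,\beta^t\rangle$ depends only on the $b_i$ with $i<k$.
\end{proof}

\begin{corollary}\label{values}
Let $t\geq 1$ and $h\in\pi_e(S_{\widehat p})^{BT}$. If $e=0$ or $e=2$, then $\langle h,\beta^t\rangle=0$. If $e=3$, then $\langle h,\beta^t\rangle$ lies in the image of $J_{\mathbb C}$.
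\end{corollary}
\begin{proof}
Combine Proposition \ref{cp} with the description of $\pi_{\leq 2}R$ in \ref{circle}. This gives the first claim. It also shows that when $e=3$ the value is a multiple of $\langle\tau,\beta^{t+1}\rangle$. So we need to see that $\langle\tau,\beta^t\rangle$ lies in the image of $J_{\mathbb C}$ for all $t\geq 1$.

The tautological line bundle gives a ring map $R\to KU$ sending $\beta$ to a Bott class. So under the corresponding map $\Sigma(BT_+)\to U$, the class $\zeta_t$ goes to a generator $u_t$ of $\pi_{2t+1}U$. Compose this map with $J_{\mathbb C}$, and apply Proposition \ref{cp} with $e=1$. We get $b_i\in\mathbb Z_p$ such that
$$J_{\mathbb C}(u_t)=\Big(\sum_{i\geq 0}p^{it}b_i\Big)\langle\tau,\beta^t\rangle\qquad\text{for all }t\geq 1.$$
For $t=\max(1,p-2)$, the left side generates the nonzero group $\pi_{2t+1}S_{\widehat p}$ (\cite{adams}). Hence $b_0$ is a unit. But then the sum in parentheses is a unit for every $t\geq 1$.
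\end{proof}

\subsection{The end of the proof}

\begin{proof}[Proof of Theorem \ref{imj}]
Since $\pi_m^S$ is finite, it is enough to treat maps $g\colon Y\to\Omega^\infty S_{\widehat p}$, for each $p$. Let $y\in\pi_mY$.

For $m=1$ and $m=3$ the map $J_{\mathbb C}$ is onto, so there is nothing to show. For $m=2$, either hypothesis on $Y$ lets us extend $y$ from $S^2$ to $BT$. Then $g_*y=\langle h,\beta\rangle$ for some $h$ of degree $0$, and this vanishes by Corollary \ref{values}.

So let $m=2t+2+d$, with $t\geq 1$ and $d\in\{0,1\}$. View $y$ as an element of $\pi_{2t+2}\Omega^dY$, and $\Omega^dg$ as a map to $\Omega^\infty F$, where $F=\Sigma^{-d}S_{\widehat p}$.

We can assume that the source is the zeroth space of an $MU$-module. Under the first hypothesis this is already so. Under the second, $\Omega^dY$ has no homotopy in odd degrees above $2t+2$. By Wilson's theorem (\cite{wilson}), the homology of $\Omega^\infty\Sigma^{2t+2}MU$ is free and concentrated in even degrees. So this space is obtained from its bottom cell $S^{2t+2}$ by attaching even cells of higher dimension. Hence $y$ extends over it, and we can use it in place of $\Omega^dY$.

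Now Proposition \ref{move} gives $g_*y=\langle h,\beta^t\rangle$ with $h\in\pi_{2+d}(S_{\widehat p})^{BT}$, and Corollary \ref{values} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{wild}]
By construction (\cite{clausen} Section 3.2), we can replace the completion of $J_{\mathbb Q_p}$ by that of $J_{\mathbb Z_p}\colon K(\mathbb Z_p)\to Pic(Sp_{\widehat p})$. As recalled in \cite{clausen} Section 4, we have
$$K(\mathbb Z_p)_{\widehat p}\simeq(L_{K(1)}S)_{\geq 0}\times(\Sigma L_{K(1)}S)_{\geq 1}\times(\Sigma KU_{\widehat p})_{\geq 3}.$$
In odd degrees $\geq 3$ the second factor has no homotopy, and the homotopy of the first comes from $(\Sigma^{-1}KU_{\widehat p})_{\geq 3}$. So every class in these degrees comes from a $2$-connected space with homotopy only in odd degrees. Looping once gives a map from a space with homotopy only in even degrees to a component of $\Omega^\infty S_{\widehat p}$. By Theorem \ref{imj}, such a map is zero on homotopy groups.
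\end{proof}

\section{A telescopic variant}\label{telsect}

So far we have used only the action of the $2$-skeleton of $BA$. For Theorem \ref{tel} we use the whole action.

Let $L$ denote $T(n)$-localization, and let $\Phi$ be the Bousfield--Kuhn functor from pointed spaces to $T(n)$-local spectra (\cite{guide}). It satisfies $\Phi\Omega^\infty\simeq L$. For $V$ finite of type $n$, the groups $\pi_*(V\wedge\Phi Y)$ are the $v_n$-periodic homotopy groups of $Y$ with coefficients in $V^\vee$.

Recall also that the norm $L(BA_+\wedge X)\to(LX)^{BA}$ is an equivalence for finite $A$ (\cite{kuhn}). The composite
$$LX\to(LX)^{BA}\simeq L(BA_+\wedge X)\to LX$$
is multiplication by an element $|BA|\in\pi_0LS$, the cardinality of $BA$. Cardinality is multiplicative for products of groups, and the image of $|B\mathbb Z/p|$ in $\pi_0E_n$ is $p^{n-1}$ (\cite{csy}, especially Lemma 5.3.3).

\begin{proof}[Proof of Theorem \ref{tel}]
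Let $V$ be finite of type $n$, with a $v_n$-self map $w$. We must show that $V\wedge\Phi g$ is null.

By the thick subcategory theorem, $(V/w)\wedge X$ is bounded above. So the fiber of
$$V\wedge X\to w^{-1}V\wedge X\simeq V\wedge LX$$
is bounded above, and it stays so after applying $(-)^{BA}$. Bounded above spectra are $T(n)$-acyclic. Hence $L(X^{BA})\simeq(LX)^{BA}$ for every finite abelian $p$-group $A$.

Applying $\Phi$ to the invariant map $g_A$, we now see that $\Phi g$ factors through
$$LX\to(LX)^{BA}\to L\big((LX)^{BA}\big)_{hBA}.$$
The norm is equivariant for translation, and $BA$ acts freely and transitively on itself. So the last term is $LX$, and the displayed composite is $|BA|$. Taking $A=(\mathbb Z/p)^r$, we find that $\Phi g$ factors through multiplication by $|B\mathbb Z/p|^r$, for every $r$.

Since $n\geq 2$, the element $|B\mathbb Z/p|$ is zero in $K(n)$-homology. The ring spectrum $V\wedge V^\vee\wedge LS$ is acyclic for the other Morava K-theories, so by the nilpotence theorem (\cite{hs}) this element is nilpotent there. Thus a power of it is null on $V\wedge LX$, and $V\wedge\Phi g$ is null.
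\end{proof}

\section{Closing remarks and speculations}\label{remarks}

\subsection{How J escapes}

At height one the cardinality $p^{n-1}$ is $1$, so the last proof gives nothing. One can also see this directly. The $A$-fixed points of the one-point compactification of a representation form the one-point compactification of its fixed subspace. So for the classical J, the retraction $\rho_A$ is matched by an operation on the source, namely passing to invariant vectors. Proposition \ref{null} says that an $MU$-module killed by $I^r$ has no comparable operation for $A=(\mathbb Z/p^r)^r$.

\subsection{The hypotheses}

The identity map of $QS^0$ shows that Theorem \ref{factor} needs some hypothesis on $X$. The real J-homomorphism hits a generator of $\pi_7^S$, which $J_{\mathbb C}$ misses. So the exact statement of Theorem \ref{imj} does not extend to all spectra of finite $MU$-length.

Our results are about maps of spaces. They do not restrict constructions which lift classes from $L_nS$ to the sphere one at a time, or one finite complex at a time.

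\subsection{Removing the loops}

Some looping is needed in Theorem \ref{factor}, since the Kahn--Priddy map $B\mathbb Z/p\to QS^0$ is essential while $L_1H\mathbb F_p=0$. We do not know whether a connectivity hypothesis on $X$ could replace it. The test case is whether the spaces $\Omega^\infty\Sigma^mk(n)$, for $m\geq 2$ and $n\geq 2$, have trivial reduced stable cohomotopy. Theorem \ref{factor} shows that every such cohomotopy class dies after five loopings. Actual vanishing would extend Lee's theorem from ordinary cohomology to connective Morava K-theory.

\begin{thebibliography}{99}
\bibitem{adams} J.~F.~Adams, \emph{On the groups $J(X)$, IV}, Topology 5 (1966).
\bibitem{ausoni} C.~Ausoni, \emph{On the algebraic K-theory of the complex K-theory spectrum}, Invent.\ Math.\ 180 (2010).
\bibitem{bm} A.~Blumberg and M.~Mandell, \emph{The localization sequence for the algebraic K-theory of topological K-theory}, Acta Math.\ 200 (2008).
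\bibitem{bhm} M.~B\"okstedt, W.-C.~Hsiang and I.~Madsen, \emph{The cyclotomic trace and algebraic K-theory of spaces}, Invent.\ Math.\ 111 (1993).
\bibitem{bous} A.~K.~Bousfield, \emph{The localization of spectra with respect to homology}, Topology 18 (1979).
\bibitem{carlsson} G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann.\ of Math.\ 120 (1984).
\bibitem{carmeli} S.~Carmeli, \emph{On the strict Picard spectrum of commutative ring spectra}, arXiv:2208.03073.
\bibitem{csy} S.~Carmeli, T.~Schlank and L.~Yanovski, \emph{Ambidexterity in chromatic homotopy theory}, Invent.\ Math.\ 228 (2022).
\bibitem{clausen} D.~Clausen, \emph{p-adic J-homomorphisms and a product formula}, arXiv:1110.5851.
\bibitem{dz} W.~Dwyer and A.~Zabrodsky, \emph{Maps between classifying spaces}, in Lecture Notes in Math.\ 1298 (1987).
\bibitem{hs} M.~Hopkins and J.~Smith, \emph{Nilpotence and stable homotopy theory II}, Ann.\ of Math.\ 148 (1998).
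\bibitem{kuhn} N.~Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent.\ Math.\ 157 (2004).
\bibitem{guide} N.~Kuhn, \emph{A guide to telescopic functors}, Homology Homotopy Appl.\ 10 (2008).
\bibitem{mathew} A.~Mathew, \emph{The homology of tmf}, Homology Homotopy Appl.\ 18 (2016).
\bibitem{msz} J.~P.~May, V.~Snaith and P.~Zelewski, \emph{A further generalization of the Segal conjecture}, Quart.\ J.\ Math.\ 40 (1989).
\bibitem{ravloc} D.~Ravenel, \emph{Localization with respect to certain periodic homology theories}, Amer.\ J.\ Math.\ 106 (1984).
\bibitem{ravseg} D.~Ravenel, \emph{The Segal conjecture for cyclic groups and its consequences}, Amer.\ J.\ Math.\ 106 (1984).
\bibitem{orange} D.~Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann.\ of Math.\ Studies 128 (1992).
\bibitem{segal} G.~Segal, \emph{The stable homotopy of complex projective space}, Quart.\ J.\ Math.\ 24 (1973).
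\bibitem{toda} H.~Toda, \emph{A topological proof of theorems of Bott and Borel--Hirzebruch for homotopy groups of unitary groups}, Mem.\ Coll.\ Sci.\ Univ.\ Kyoto 32 (1959).
\bibitem{west} C.~Westerland, \emph{A higher chromatic analogue of the image of J}, Geom.\ Topol.\ 21 (2017).
\bibitem{wilson} W.~S.~Wilson, \emph{The $\Omega$-spectrum for Brown--Peterson cohomology, Part I}, Comment.\ Math.\ Helv.\ 48 (1973).
\bibitem{yuan} A.~Yuan, \emph{Integral models for spaces via the higher Frobenius}, J.\ Amer.\ Math.\ Soc.\ 36 (2023).
\end{thebibliography}

\end{document}
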